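\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,tikz}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\xc}{\operatorname{xc}}
\newcommand{\cc}{\operatorname{cc}}
\newcommand{\rk}{\operatorname{rk}_+}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}

\begin{document}

\title{Strong linear programming formulations from Boolean circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{LP formulations from Boolean circuits}
\institute{}
\maketitle

\begin{figure}
\centering
\begin{tikzpicture}[scale=2]
\draw[fill=gray!50] (.125,0)--(1,0)--(1,1)--(0,1)--(0,.125)--cycle;
\draw[dashed] (0,0) rectangle (1,1);
\draw[fill=white] (0,0) circle (.03);
\foreach \c in {(1,0),(1,1),(0,1)} \fill \c circle (.03);
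\begin{scope}[xshift=1.8cm]
\draw[fill=gray!50] (1,0)--(1,1)--(0,1)--cycle;
\draw[dashed] (0,0) rectangle (1,1);
\draw[fill=white] (0,0) circle (.03);
\foreach \c in {(1,0),(1,1),(0,1)} \fill \c circle (.03);
\end{scope}
\end{tikzpicture}
\caption{Cutting off a point rejected by a circuit. \textbf{(Left)} Formulating each gate separately may remove an exponentially small corner. \textbf{(Right)} Theorem~\ref{thm:notch} removes the full corner, at all rejected points at once.}
\label{fig:corner}
\end{figure}

\begin{abstract}
We show that, for two classes of polytopes, linear programs are as concise as Boolean circuits. Fiorini, Huynh, and Weltge asked which $0/1$ sets of constant notch have extended formulations of polynomial size, and proved that a polynomial-size formula suffices. We settle the question: these are exactly the sets with polynomial-size circuits. We prove the same equivalence for lattice polygons. It follows that 1) the nonnegative rank of Hrube\v{s}'s distance matrix, introduced to bound formula size, is polynomially equivalent to circuit size, 2) the integer hull of a disc of radius $R$ has a formulation of size $(\log R)^{O(1)}$, and 3) explicit lattice polygons of superpolylogarithmic extension complexity exist if and only if $\mathsf{E}\not\subseteq\mathsf{P/poly}$. The formulations take disjunctions over the values of a new hash function, whose collision bound can be certified by a small linear program.
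\end{abstract}

\section{Introduction}

The feasible region of a discrete optimization problem is often given by a program that recognizes its points, such as a Boolean circuit or a trained neural network. One would like to turn a short program into a small linear programming (LP) description of the convex hull. This is impossible in general, even when optimization is easy, because the matching polytope needs exponentially many inequalities in every dimension to which it can be lifted~\cite{Rothvoss17}.

The obstacle in that example is a complicated family of deep cuts. It is natural to ask what happens when every cut is shallow, or when the polytope lies in the plane. In both cases, counting shows that most polytopes have no small description~\cite{FHW,FRT,Rothvoss13}. In this paper we determine which ones do.

\subsection{Extended formulation preliminaries}

An \emph{extended formulation} of a polytope $P$ is a linear system whose solution set projects onto $P$. Its size is its number of inequalities, and the least possible size is the \emph{extension complexity} $\xc(P)$.

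Every linear inequality on $[0,1]^n$ can be written as
\begin{equation}\label{eqn:standard}
\sum_{i:a_i=0}c_ix_i+\sum_{i:a_i=1}c_i(1-x_i)\geq c_0,
\qquad a\in\{0,1\}^n,\quad c\in\bbR^n_{\geq0}.
\end{equation}
It has \emph{notch} at most $\nu$ if it holds at all vertices of the cube whose Hamming distance from $a$ is at least $\nu$. The notch of a nonempty set $S\subseteq\{0,1\}^n$ is the largest notch of an inequality valid for $S$. Equivalently, it is the least $\nu$ such that $S$ meets every $\nu$-dimensional face of the cube~\cite{BFHW,FHW}.

Our main contribution is a formulation of size $n^{O(\nu)}s^{O(1)}$ that implies all valid inequalities of notch at most $\nu$, for any set with a circuit of size $s$. With a converse due to Rothvo\ss, this answers the question, raised in the section on constant notch sets of~\cite{FHW}, of which such sets have compact formulations. The same method characterizes the extension complexity of lattice polygons up to a polynomial.

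Our approach resembles the treatment of the ReLU neuron by Anderson, Huchette, Tjandraatmadja, and Vielma~\cite{AHTV}. They give each case of a disjunction its own copy of the input. They then show that this small ``multiple choice'' formulation implies an exponential family of facets, each obtained by choosing one of two bounds in every coordinate. We also derive exponential families coordinate by coordinate from multiple choice formulations. However, our cases are the values of a hash of the entire computation, instead of the states of a single unit.

\subsection{Relevant prior work}

Multiple choice formulations go back to Balas~\cite{Balas}. Hrube\v{s}~\cite{Hrubes12} connected nonnegative rank to formula size through the matrix $\dist(a,x)-1$, where $a\notin S$, $x\in S$, and $\dist$ is Hamming distance. The monotone version of this connection has given both lower bounds~\cite{GJW} and formulations~\cite{BFHS}. Closest to our work, Fiorini, Huynh, and Weltge~\cite{FHW} improve on results of Bienstock and Zuckerberg~\cite{BZ} and obtain all valid inequalities of notch $\nu$ in size $O(n|\phi|^\nu)$, where $\phi$ is a \emph{formula} for $S$. For circuits, Hrube\v{s}~\cite{Hrubes20} showed that $\dist(a,x)-\varepsilon$ has small nonnegative rank for some $\varepsilon>0$ depending on the circuit. We reach $\varepsilon=1$.

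In the plane, regular $N$-gons have formulations of size $O(\log N)$~\cite{BN,FRT}, and all $N$-gons have formulations of sublinear size~\cite{Shitov}. A counting argument gives lattice $N$-gons of extension complexity $\Omega(\sqrt{N/\log N})$~\cite{FRT}. We know of no explicit example with polynomially bounded coordinates and superpolylogarithmic extension complexity. Corollary~\ref{cor:explicit} explains why.

We borrow several ideas. Locating the first difference between two strings by hashing prefixes, and tolerating failed steps along the way, are familiar from~\cite{FRPU,Nisan}. Hashing along a tree is due to Wegman and Carter~\cite{WC}. Randomized protocols give formulations when they compute slacks exactly in expectation~\cite{FFGT}, and our main task is to account for a protocol's errors within that model. We also use syndrome trellises~\cite{Wolf} and Chan's shifted grids~\cite{Chan}.

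\subsection{Starting assumptions and notation}\label{sec:notation}

Circuits have fan-in two, and their size includes the inputs. For $S\subseteq\{0,1\}^n$ with $n\geq2$, let $\cc(S)$ be the least size of a circuit deciding $S$. For a polygon $P\subseteq[0,2^L]^2$ with integer vertices, let $\cc(P)$ be the least size of a circuit that maps an integer $t\in[0,2^L]$ to the endpoints of the vertical section of $P$ at $t$, written as fractions, or reports that the section is empty. We write $[k]=\{1,\ldots,k\}$.

The \emph{nonnegative rank} $\rk(X)$ is the least number of nonnegative rank-one matrices that sum to $X$. A \emph{slack matrix} has inequalities as rows and points as columns. We use Yannakakis's theorem~\cite{Yannakakis} in the following form.
\begin{itemize}
\item If $\xc(P)=r$, then any slack matrix of inequalities valid for $P$ against points of $P$ has nonnegative rank at most $r+1$.
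\item If the slack matrix of a linear system against a finite set $S$ has nonnegative rank $r$, then some polyhedron that contains $S$ and satisfies the system has a formulation of size $r$.
\end{itemize}

Products of matrices are entrywise, and scalars stand for constant matrices. We write $X\preceq Y$ if $Y-X$ is nonnegative and $\rk(Y-X)$ is bounded by a fixed polynomial in the parameters of the statement being proved. We write $|X|\preceq Y$ if both $X\preceq Y$ and $-X\preceq Y$. Three elementary rules are used throughout.
\begin{enumerate}
\item \emph{Sums and products.} Nonnegative rank is subadditive and submultiplicative. So we may add polynomially many relations, and multiply a relation by a bounded number of matrices that are $\succeq0$. In particular, $|X|\preceq Y$ and $|X'|\preceq Y'$ imply $|XX'|\preceq YY'$.
\item \emph{Disjunction.} We may split the rows or the columns into polynomially many classes and prove a relation on each class. For columns, this is the multiple choice formulation. In particular, a nonnegative matrix with polynomially many distinct columns is $\succeq0$.
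\item \emph{Substitution.} Deleting or repeating rows and columns preserves a relation.
\end{enumerate}
Our results concern the existence of formulations. The exponents are large, and we have not tried to optimize them.

\section{The Boolean circuit}

If a circuit accepts $x$ and rejects $a$, then $x$ and $a$ differ somewhere. This section makes that fact available to a small LP.

\subsection{A gate-by-gate formulation}

The standard formulation has a variable for each gate and imposes the convex hull of each gate's truth table. The pieces are ideal, but their composition can be very weak.

\begin{example}
Take inputs $x_1,x_2$ followed by $m$ layers of two gates. Each gate is the OR of the two values in the preceding layer, and we require the last layer to equal $1$. The hull of an OR gate is $\max\{y',y''\}\leq y\leq\min\{1,y'+y''\}$, so a fractional value can double in every layer. The relaxation therefore contains $x=(2^{-m},2^{-m})$, although $x_1+x_2\geq1$ is valid. See Figure~\ref{fig:corner}.
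\end{example}

Here a single discrepancy at the input is counted once for each path to the output. It would be better to count only the first position at which the two computations differ. Doing so exactly means testing long strings for equality, which takes exponential rank.

\subsection{A multiple choice formulation over hash values}

We replace the equality test by an average of hash tests. Index the rows by $V\in\{0,1\}^n$ and the columns by $U\in\{0,1\}^n$. Let $d_i=\ind{U_i\neq V_i}$, so that $\dist=\sum_id_i$.

\begin{proposition}\label{prop:hash}
For every $n$ and $0<\delta\leq1/2$ there are matrices $e_0=1,e_1,\ldots,e_n$ such that, with ranks polynomial in $n/\delta$,
\begin{subequations}
\begin{align}
0\preceq e_j&\preceq1 &&\forall j,\label{eqn:hash-a}\\
(1-d_j)(e_{j-1}-e_j)&=0 &&\forall j\geq 1,\label{eqn:hash-b}\\
d_ie_j&\preceq\delta d_i &&\forall i\leq j.\label{eqn:hash-c}
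\end{align}
\end{subequations}
\end{proposition}
\begin{proof}
See Appendix~\ref{app:hash}.\qed
\end{proof}

The entry $e_j(V,U)$ is the probability that the first $j$ bits of $U$ and $V$ have the same hash. Many hash families satisfy \eqref{eqn:hash-c} entrywise. The point is that ours satisfies it with small nonnegative rank. It compresses its input in $k\approx\log n/\log\log n$ stages, and each stage has a collision bound that can be checked on a few symbols. The stages share $2k$ short seeds, and a stage that fails with one seed is tried again with the next.

We record two consequences. The first sums \eqref{eqn:hash-b}, and the second follows from $(1-\delta)d_i\preceq d_i(1-e_j)$:
\begin{equation}\label{eqn:conseq}
1-e_j=\sum_{i\leq j}d_i(e_{i-1}-e_i),\qquad
(1-\delta)d_i\preceq1-e_j\quad\forall i\leq j.
\end{equation}

\subsection{A formulation with constant loss}

Hashing the list of gate values reduces the exponential loss of the gate-by-gate formulation to a constant.

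\begin{proposition}\label{prop:circuit}
Let $\varphi$ be computed by a circuit of size $s$. With ranks polynomial in $s$:
\begin{enumerate}
\item[(i)] if $\varphi$ is Boolean, then $\ind{\varphi(U)\neq\varphi(V)}\preceq2\dist$;
\item[(ii)] if $\varphi$ takes values in $[-1,1]$, output as fractions, then $|\varphi(U)-\varphi(V)|\preceq24\dist$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) List the values of all $s$ nodes in topological order, once for input $U$ and once for input $V$. Apply Proposition~\ref{prop:hash} to these two strings with $\delta=1/(16s)$, and denote the resulting matrices by $\hat d_p$ and $\hat e_p$. By \eqref{eqn:conseq}, $1-\hat e_s\preceq\sum_p\hat d_p\hat e_{p-1}$.

The input nodes contribute at most $\dist$ to this sum. If $p$ is a gate with predecessors $p',p''$, then $\hat d_p\preceq\hat d_{p'}+\hat d_{p''}$, because the inequality holds entrywise and involves only three bits of the column. Hence
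\[
\hat d_p\hat e_{p-1}\preceq\delta(\hat d_{p'}+\hat d_{p''})\preceq4\delta(1-\hat e_s).
\]
Summing gives $1-\hat e_s\preceq\dist+\frac14(1-\hat e_s)$. Every node $p$, including the output, therefore satisfies $\hat d_p\preceq\frac{16}{15}(1-\hat e_s)\preceq2\dist$.

(ii) After scaling numerator and denominator by a power of two, the circuit outputs finite binary expansions of $\xi+1\in[0,2]$ and $\zeta\in[\frac12,1]$ with $\varphi=\xi/\zeta$. The digits have total weight at most $4$ and $2$, respectively. Applying (i) to each digit gives $|\xi(U)-\xi(V)|\preceq8\dist$ and $|\zeta(U)-\zeta(V)|\preceq4\dist$. The claim follows from
\[
\varphi(U)-\varphi(V)=\frac{1}{\zeta(V)}\Big(\xi(U)-\xi(V)-\varphi(U)\big(\zeta(U)-\zeta(V)\big)\Big),
\]
since $|1/\zeta(V)|\preceq2$ and $|\varphi(U)|\preceq1$.\qed
\end{proof}

\section{Exact formulations}

To describe a convex hull exactly, we must arrange that hashing errors occur only where there is slack to pay for them. For the converse direction we use a rounding theorem of Rothvo\ss~\cite{Rothvoss13}, in the following form.

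\begin{proposition}\label{prop:rounding}
Let $X\subseteq\bbZ^n\cap[0,\Delta]^n$ be the set of integer points of this box that satisfy a system $Ax\leq b$ with integer entries of absolute value at most $\Delta$. If the slack matrix of the system against $X$ has nonnegative rank $r$, then $X$ has a circuit of size $(n+r+\log\Delta)^{O(1)}$.
\end{proposition}
\begin{proof}
For completeness, Appendix~\ref{app:rounding} recalls the argument.\qed
\end{proof}

\subsection{Sets of bounded notch}

\begin{theorem}\label{thm:notch}
Let $\emptyset\neq S\subseteq\{0,1\}^n$ and $1\leq\nu\leq n$. For any finite family of valid inequalities of notch at most $\nu$, the slack matrix against $S$ has nonnegative rank $n^{O(\nu)}\cc(S)^{O(1)}$. In particular, if $S$ has notch at most $\nu$, then
\[
\xc(\Conv(S))\leq n^{O(\nu)}\cc(S)^{O(1)}.
\]
\end{theorem}
\begin{proof}
Ranks in this proof are polynomial in $n^\nu$ and $\cc(S)$. Take a prime $q$ with $n<q\leq2n$, and define the syndrome
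\[
H(x)=\Big(\sum_{i=1}^ni^jx_i\bmod q\Big)_{j=0}^{4\nu-2}.
\]
Any $4\nu-1$ columns of this Vandermonde system are independent. So distinct points of $\{0,1\}^n$ with the same syndrome are at distance at least $4\nu$.

We take the disjunction over the $n^{O(\nu)}$ syndromes. Fix one, and let $\Lambda\subseteq\{0,1\}^n$ be its preimage. The points of $\Lambda$ correspond to the source--sink paths of a layered network whose nodes record a position and a partial syndrome. The flow polytope of this network is a formulation of $\Conv(\Lambda)$ of size $n^{O(\nu)}$. Deleting arcs gives the same bound when one coordinate is fixed.

Consider the columns $x\in S\cap\Lambda$. The rows that are valid on all of $\Lambda$ are handled by the flow formulation. For each other row \eqref{eqn:standard}, choose a violating point $w\in\Lambda$. Then $w\notin S$ and $\dist(a,w)<\nu$. We claim that
\begin{equation}\label{eqn:far}
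\dist(w,x)\succeq2\nu.
\end{equation}

Apply Proposition~\ref{prop:hash} to $(V,U)=(w,x)$ with $\delta=1/(5n)$, and put $F=\sum_jd_je_{j-1}$. The circuit accepts $x$ and rejects $w$, so Proposition~\ref{prop:circuit}(i) gives $1\preceq2\dist$. Thus $e_n\preceq2e_n\dist\preceq2n\delta$. By \eqref{eqn:conseq}, $F=1-e_n+\sum_jd_je_j$, and hence $\frac35\preceq F\preceq\frac65$.

Next, the inequality $\dist(w,x)\geq4\nu$ is valid on $\{x\in\Lambda:x_j\neq w_j\}$. The flow formulation of this set gives $d_j(\dist-4\nu)\succeq0$. Multiplying by $e_{j-1}$ and summing over $j$, we obtain
\[
\tfrac65\dist\succeq F\dist\succeq4\nu F\succeq\tfrac{12}5\nu,
\]
which is \eqref{eqn:far}.

The triangle inequality holds in each coordinate separately, so $\dist(a,x)\succeq\dist(w,x)-\dist(a,w)\succeq\nu$. Finally, the polytope $\{z\in[0,1]^n:\sum_iz_i\geq\nu\}$ is integral, so $c\cdot z\geq c_0$ is valid for it by the definition of notch. Substitute $z_i=\ind{x_i\neq a_i}$. By LP duality, the slack of \eqref{eqn:standard} is a nonnegative combination of $1$, $z_i$, $1-z_i$, and $\dist(a,x)-\nu$, with coefficients depending only on the row. Each of these matrices is $\succeq0$.\qed
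\end{proof}

\begin{corollary}\label{cor:notch}
Let $\emptyset\neq S\subsetneq\{0,1\}^n$, and let $D_S=(\dist(a,x)-1)_{a\notin S,\,x\in S}$. Then $\cc(S)$ and $n+\rk(D_S)$ are polynomially related. For sets of constant notch, both are polynomially related to $n+\xc(\Conv(S))$.
\end{corollary}
\begin{proof}
The inequalities $\dist(a,x)\geq1$ for $a\notin S$ are valid, have notch one, and define $S$ within $\{0,1\}^n$. Apply Theorem~\ref{thm:notch}, Proposition~\ref{prop:rounding}, and the bound $\rk(D_S)\leq\xc(\Conv(S))+1$.\qed
\end{proof}

So a family of constant notch has compact formulations exactly when it lies in $\mathsf{P/poly}$. Moreover, lower bounds on $\rk(D_S)$ cannot separate polynomial-size formulas from polynomial-size circuits.

\subsection{Lattice polygons}

\begin{theorem}\label{thm:polygon}
Every polygon $P\subseteq[0,2^L]^2$ with integer vertices satisfies
\[
\xc(P)\leq(L+\cc(P))^{O(1)}\quad\text{and}\quad\cc(P)\leq(L+\xc(P))^{O(1)}.
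\]
\end{theorem}
\begin{proof}
See Appendix~\ref{app:polygon}.\qed
\end{proof}

The slacks of a polygon range over exponentially many orders of magnitude, so a uniform error bound is not enough. The proof surrounds each edge by nested windows, one for each dyadic value $\theta$ of the slack. A collision at that window costs a small fraction of $\theta$. It can only affect points outside the window, whose slack is at least $\theta$.

\begin{corollary}
The convex hull of the integer points in a disc of integer radius $R\geq2$ about the origin has extension complexity $(\log R)^{O(1)}$.
\end{corollary}
\begin{proof}
A linear function can be optimized over the integer points of a convex semialgebraic set in polynomial time when the dimension is fixed~\cite{KP}. By the equivalence of optimization and separation~\cite{GLS}, the vertical sections of the hull are then computable in time $(\log R)^{O(1)}$. Translate the hull and apply Theorem~\ref{thm:polygon}.\qed
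\end{proof}

This polygon has $\Theta(R^{2/3})$ vertices~\cite{BB}. Call a sequence of lattice polygons $P_L\subseteq[0,2^L]^2$ \emph{explicit} if the vertices of $P_L$ can be listed in time $2^{O(L)}$, which is polynomial in the side length of the grid. Recall that $\mathsf{E}$ is the class of languages decidable in time $2^{O(n)}$.

\begin{corollary}\label{cor:explicit}
There is an explicit sequence for which $\xc(P_L)$ is not bounded by a polynomial in $L$ if and only if $\mathsf{E}\not\subseteq\mathsf{P/poly}$.
\end{corollary}
\begin{proof}
The bits of the vertical sections of an explicit sequence form a language in $\mathsf{E}$. If $\mathsf{E}\subseteq\mathsf{P/poly}$, then $\cc(P_L)$ is polynomial in $L$, and so is $\xc(P_L)$.

Conversely, take a language in $\mathsf{E}\setminus\mathsf{P/poly}$, and read its words of length $\lfloor L/2\rfloor-2$ as integers. Let $P_L$ be the hull of the points $(t,t^2)$ for which $t\in\{0,1,2\}$ or $t-3$ is such a word. By strict convexity, $P_L$ contains no other point $(t,t^2)$. A circuit for the sections of $P_L$ therefore decides the language, and so $\xc(P_L)$ is not polynomially bounded.\qed
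\end{proof}

\appendix
\section{Deferred proofs}

\subsection{Proof of Proposition~\ref{prop:hash}}\label{app:hash}

Let $k\geq2$ be the least integer with $k^k\geq\max\{n,1/\delta\}$, and take a prime $q$ with $12k^2\leq q\leq24k^2$. Then $q^{O(k)}=k^{O(k)}$ is polynomial in $n/\delta$. We use the following instance of the disjunction rule: a nonnegative matrix that depends on the column only through $O(k)$ elements of $\bbF_q$ is $\succeq0$. Call such a matrix \emph{local}.

\paragraph{The hash.}
Pad a string $U$ with zeros and view it as an array $[k]^k\to\bbF_q$. A seed is a vector $r=(\alpha_1,\beta_1,\ldots,\alpha_{2k},\beta_{2k})\in\bbF_q^{4k}$. For $0\leq l\leq k$ and $0\leq j\leq2k$, we define arrays $A_{l,j}:[k]^{k-l}\to\bbF_q$. Set $A_{0,0}=U$, and let all other arrays with $l=0$ or $j=0$ be zero. For $0\leq l<k$ and $j\geq1$, using $0^0=1$, set
\[
\tilde A_{l,j}=\sum_{j'=0}^{j-1}\alpha_j^{\,j'}A_{l,j'},\qquad
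A_{l+1,j}(u)=\sum_{v=1}^k\beta_j^{\,v-1}\tilde A_{l,j}(v,u).
\]
Each $A_{l,j}$ is linear in $U$ and depends only on the first $j$ pairs of the seed. The hash is $h_r(U)=(A_{k,j})_{j=1}^{2k}\in\bbF_q^{2k}$.

Let $U_{\leq j}$ be $U$ with all bits after the $j$th replaced by zero, and define
\[
e_j=\avg_r\ind{h_r(U_{\leq j})=h_r(V_{\leq j})}.
\]
Each indicator and its complement are local, and there are $q^{4k}$ seeds. This gives \eqref{eqn:hash-a}. Linearity gives \eqref{eqn:hash-b}. For \eqref{eqn:hash-c} it suffices, by substituting truncated strings, to prove $d_i\avg_re^r\preceq\delta d_i$, where $e^r=\ind{h_r(U)=h_r(V)}$.

\paragraph{Following one difference.}
Identify position $i$ with $(i_1,\ldots,i_k)\in[k]^k$, and let $u_l=(i_{l+1},\ldots,i_k)$. Let $Z_{l,j}$ be the value of $A_{l,j}(u_l)$ for $U$ minus its value for $V$. Thus $Z_{0,0}\neq0$ exactly when $d_i=1$.

When $d_i=1$, run the following process. At time $j=1,2,\ldots$, if there have been $l$ successes so far, record a success $\mathsf S$ if $Z_{l+1,j}\neq0$, and a failure $\mathsf F$ otherwise. Stop after $k$ successes or $2k$ steps.

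For a word $\pi$ of outcomes, let $J^r_\pi$ indicate that $d_i=1$ and that the process begins with $\pi$. The word $\pi$ determines which entries are tested, so $J^r_\pi$ is local. Put $J_\pi=\avg_rJ^r_\pi$. The empty word gives $d_i$. If the process continues after $\pi$, then $J_\pi=J_{\pi\mathsf S}+J_{\pi\mathsf F}$, and we claim that
\begin{equation}\label{eqn:failure}
J_{\pi\mathsf F}\preceq\frac{3k}{q}J_\pi.
\end{equation}

Suppose that $\pi$ has length $j-1$ and contains $l$ successes. Fix the first $j-1$ pairs of the seed. This determines $J=J^r_\pi$ and $Z_{l,0},\ldots,Z_{l,j-1}$. Wherever $J=1$, one of these values is nonzero: the one from the last success, or $Z_{0,0}$ if $l=0$. So $Y=\sum_{j'<j}\alpha_j^{\,j'}Z_{l,j'}$ is a nonzero polynomial in $\alpha_j$ of degree less than $2k$, and
\[
J\cdot\Big(\frac{2k}q-\avg_{\alpha_j}\ind{Y=0}\Big)\succeq0.
\]
Indeed, this matrix is nonnegative, and it depends on the column only through the entries tested by $\pi$, the bit $U_i$, and the entries $A_{l,j'}(u_l)$ for $j'<j$.

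Now fix $\alpha_j$ as well. Then $Z_{l+1,j}$ is a polynomial in $\beta_j$ of degree less than $k$, and its coefficient of $\beta_j^{\,i_{l+1}-1}$ is $Y$. Hence
\[
\ind{Y\neq0}\cdot\Big(\frac kq-\avg_{\beta_j}\ind{Z_{l+1,j}=0}\Big)\succeq0,
\]
since this nonnegative matrix depends on the column only through the $k$ entries $\tilde A_{l,j}(\cdot,u_{l+1})$. Combine the two displays with the local relation
\[
\ind{Z_{l+1,j}=0}\preceq\ind{Y=0}+\ind{Y\neq0}\ind{Z_{l+1,j}=0},
\]
multiplied by $J$. Averaging over the seed proves \eqref{eqn:failure}.

\paragraph{Counting failures.}
If the process reaches $k$ successes, then some $Z_{k,j}$ is nonzero, so $e^r=0$. Otherwise it ends with one of at most $4^k$ words $\pi$, each containing more than $k$ failures. For each such word, \eqref{eqn:failure} and $J_{\pi'\mathsf S}\preceq J_{\pi'}$ give $J_\pi\preceq(3k/q)^kd_i$. Using $J^r_\pi e^r\preceq J^r_\pi$, we conclude that
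\[
d_i\avg_re^r\preceq4^k(3k/q)^kd_i\preceq k^{-k}d_i\preceq\delta d_i.
\]
In total we added $q^{O(k)}$ matrices, each of nonnegative rank $q^{O(k)}$.\qed

\subsection{Proof of Proposition~\ref{prop:rounding}}\label{app:rounding}

Write $b-Ax=Ty(x)$ for $x\in X$, using the ordinary matrix product, with $T\geq0$ and $y(x)\in[0,1]^r$. Scale so that every coordinate of $y$ attains the value $1$. The entries of $T$ are then at most $\Delta(n\Delta+1)$.

Choose a basis of maximum volume among the rows of $(A,T,b)$, indexed by a set $I$ of size $m\leq n+r+1$. By Cramer's rule, every row is a combination of the basis rows with coefficients in $[-1,1]$. Round the entries of $T_I$ to multiples of $1/(4mr)$ to obtain $\tilde T$. Accept an integer point $x$ of the box if
\[
\|A_Ix+\tilde Ty-b_I\|_\infty\leq\frac1{4m}\quad\text{for some }y\in[0,1]^r.
\]
Every point of $X$ is accepted. If $x$ is accepted, then $\|A_Ix+T_Iy-b_I\|_\infty\leq1/(2m)$, and so $\|Ax+Ty-b\|_\infty\leq1/2$. Since $Ty\geq0$ and $Ax-b$ is integral, $Ax\leq b$. The test is an LP of polynomial encoding length, so it has a circuit of polynomial size.\qed

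\subsection{Proof of Theorem~\ref{thm:polygon}}\label{app:polygon}

We may assume $L\geq3$. Let $f:\bbR\to\bbR$ be the maximum of the affine functions that define the lower edges of $P$. The upper edges are treated symmetrically throughout.

\paragraph{From formulations to circuits.}
The polygon $(P+\bbR_{\geq0}(0,1))\cap\{x_2\leq2^L\}$ has extension complexity at most $\xc(P)+2$. Stretch it vertically by the factor $2^{2L+1}$ and apply Proposition~\ref{prop:rounding}. For an integer $t$ in the projection of $P$, binary search with the resulting circuit finds $f(t)$ to within $2^{-2L-1}$. Since $f(t)$ has denominator at most $2^L$, continued fractions recover it exactly. This proves the second inequality.

\paragraph{From circuits to formulations.}
Ranks are now polynomial in $L+\cc(P)$. There are at most two vertical edges. The slack of a vertex $(t,y)$ at a lower edge $\ell$ is $(y-f(t))+(f(t)-\ell(t))$, and the first term is nonnegative and depends only on the column. It therefore suffices to prove $M\succeq0$, where
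\[
M(\ell,t)=f(t)-\ell(t),\qquad t\in\bbZ\cap[0,2^L].
\]
The breakpoints of $f$ are integers. So small circuits evaluate $f$ and its right derivative $f'_+$ at all rational points of polynomial encoding length.

For a row $\ell$, put $g=f-\ell$. This function is convex, nonnegative, and $2^{L+1}$-Lipschitz. Choose $a\in[0,2^L]$ such that $g$ vanishes on $[a-\frac12,a+\frac12]$.

\paragraph{Windows.}
Let $I=3L$ and $p=6L+3$. For a shift $h\in\{0,\ldots,p-1\}$ and $0\leq i\leq I$, the \emph{windows} of length $2^i$ are the intervals $2^Ih/p+2^i[m,m+1)$ with $m\in\bbZ$. Let $W_i$ be the one containing $a$.

Because $p$ is odd, the relative position of $a$ in $W_i$ runs through $p$ equally spaced values modulo $1$ as $h$ varies. At most two of them are within distance less than $1/p$ of $0$. Since $p>2(I+1)$, some shift satisfies
\begin{equation}\label{eqn:deep}
\text{both endpoints of $W_i$ are at distance at least $2^i/p$ from $a$, for all $i$.}
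\end{equation}
Split the rows according to such a shift, and fix it. As $2^I/p\geq2^{L+1}$, the window $W_I$ contains $[0,2^L]$ and is the same for all rows.

Give each point of $W_I$ an $I$-bit address, whose first $j$ bits identify its window of length $2^{I-j}$. Let $V$ be the address of $a$, and $U$ the address of $t$. Apply Proposition~\ref{prop:hash} to these strings, with
\[
B=9p,\qquad\eta=\frac1{96B},\qquad\delta=\frac{\eta}{48I}.
\]
If a small circuit computes $\varphi\in[-1,1]$ from the first $j$ bits, then Proposition~\ref{prop:circuit}(ii), \eqref{eqn:hash-c}, and \eqref{eqn:conseq} give
\begin{equation}\label{eqn:transfer}
\big|e_j\cdot(\varphi(U)-\varphi(V))\big|\preceq24\,e_j\sum_{i\leq j}d_i\preceq\eta(1-e_j).
\end{equation}

\paragraph{Levels.}
Let $\theta_k=2^{k-2L}/(4p)$ for $0\leq k\leq K$, where $K=O(L)$ is chosen so that $\theta_K>2^{L+I+1}$. For each row, let $i_k$ be the least $i<I$ such that $g\geq\theta_k$ at both endpoints of $W_i$. If there is none, let $i_k=I$. We need three facts.
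\begin{enumerate}
\item[(a)] We have $1\leq i_0\leq\cdots\leq i_K=I$, because $g$ vanishes at an endpoint of $W_0$ and is less than $\theta_K$ on $W_I$. If $i_k<I$, then $g\geq\theta_k$ outside $W_{i_k}$, by convexity.
\item[(b)] We have $i_{k+1}-i_k\leq\lceil\log_22p\rceil$. Indeed, if $i_k<I$, convexity gives $g\geq2\theta_k$ at distance $2^{i_k+1}$ or more from $a$, and \eqref{eqn:deep} applies.
\item[(c)] Write $W_{i_k}=[w,w+\lambda)$. There is a multiple $\mu_k\in(0,1)$ of $1/(8p)$ such that $g<\theta_k$ at all points within distance $\lambda/(8p)$ of $w+\mu_k\lambda$. Indeed, $g<\theta_k$ on the segment from $a$ to some endpoint of $W_{i_k-1}$, and this segment has length at least $\lambda/(2p)$.
\end{enumerate}

\paragraph{The slack in local coordinates.}
Fix a row and a level $k$, and drop the subscript from $\theta_k$ and $\mu_k$. For any window $[w,w+\lambda)$ with $\lambda=2^{i_k}$, let $T_w$ be the tangent to $f$ at $w+\mu\lambda$, with slope $f'_+$. Let $w_V$ and $w_U$ be the left endpoints of the windows of this length that contain $a$ and $t$. Define
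\begin{gather*}
u=(t-w_U)/\lambda,\qquad\psi=\min\{f(t)-T_{w_U}(t),\,3B\theta\},\\
\chi(v)=(T_{w_V}-\ell)(w_V+\lambda v),\qquad N_k=\psi+\chi(u),\qquad E_k=e_{I-i_k}.
\end{gather*}
Once $i_k$ and $\mu_k$ are fixed, $u\in[0,1]$ and $\psi\in[0,3B\theta]$ depend only on the column, while the affine function $\chi$ depends only on the row. By (c) and convexity, $0\leq\chi(\mu)\leq\theta$ and the slope of $\chi$ has absolute value at most $8p\theta$. So $|\chi|\leq B\theta$ on $[0,1]$. Writing $\chi(u)=(1-u)\chi(0)+u\chi(1)$, we obtain
\begin{equation}\label{eqn:bounded}
|N_k|\preceq4B\theta_k.
\end{equation}

At the top level, $E_K=1$ and $w_U=w_V$. Thus $M-N_K=f(t)-T_{w_U}(t)-\psi$, which is nonnegative and depends only on the column and $\mu_K$.

At the bottom level, note that distinct slopes of $f$ differ by at least $2^{-2L}$. Hence $g<\theta_0$ only at distance less than $1/(4p)$ from the zero set of $g$. As $\lambda\geq2$, fact (c) puts the point of tangency in the interior of this zero set. So $\chi=0$ and $N_0=\psi$. Altogether,
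\begin{equation}\label{eqn:ends}
M\succeq E_KN_K\qquad\text{and}\qquad E_0N_0\succeq0.
\end{equation}

\paragraph{Comparing consecutive levels.}
Use unprimed symbols for level $k$ and primed symbols for level $k+1$, so that $\theta'=2\theta$. Let $\hat\chi$ be the affine function obtained by rounding $\chi'(0)$ and $\chi'(1)$ down to multiples of $\theta/4$. Split the rows according to $i_k$, $i_{k+1}$, $\mu$, $\mu'$, $\hat\chi$, and the bits of $V$ in positions $I-i_{k+1}+1,\ldots,I-i_k$. By (b) there are polynomially many classes. Fix one.

Let $z$ indicate that $U$ and $V$ agree in those positions. Within the class, $z$ depends only on the column. By \eqref{eqn:hash-b} we have $zE'=zE$, and therefore
\begin{equation}\label{eqn:split}
E'N'-EN=-(1-z)EN+zE(N'-N)+(1-z)E'N'.
\end{equation}
We bound the three terms in turn.

\emph{First term.} We have $1-z\preceq\sum d_i$, summed over the $O(\log p)$ positions above. By \eqref{eqn:hash-c} and \eqref{eqn:conseq}, $(1-z)E\preceq\eta(1-E)$. With \eqref{eqn:bounded}, this gives
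\begin{equation}\label{eqn:term1}
-(1-z)EN\succeq-4B\eta\theta(1-E).
\end{equation}

\emph{Second term.} For a window $[w,w+\lambda)$ inside the window $[w',w'+\lambda')$, put $\omega_w(v)=(T'_{w'}-T_w)(w+\lambda v)$. Call $w$ \emph{good} if $|\omega_w(0)|$ and $|\omega_w(1)|$ are at most $3B\theta$. Let $\bar\omega_w=\omega_w$ if $w$ is good, and $\bar\omega_w=0$ otherwise. Small circuits compute goodness, $\bar\omega_w(0)$, and $\bar\omega_w(1)$ from the first $I-i_k$ bits of an address. The bounds on $\chi$ and $\chi'$ show that $w_V$ is good. Let $\gamma$ indicate that $w_U$ is good.

When $z=1$, the windows of $t$ are nested in the same relative position as those of $a$, so $\chi'(u')-\chi(u)=\omega_{w_V}(u)$. Hence
\[
z\gamma(N'-N)=z\gamma\big(\psi'+\omega_{w_U}(u)-\psi\big)+z\gamma\big(\bar\omega_{w_V}(u)-\bar\omega_{w_U}(u)\big).
\]
The first summand depends only on the column. It is nonnegative, because for good $w_U$,
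\[
\psi'+\omega_{w_U}(u)=\min\{f(t)-T_{w_U}(t),\,6B\theta+\omega_{w_U}(u)\}\geq\psi.
\]
For the second summand, apply \eqref{eqn:transfer} to $\bar\omega_w(0)/(3B\theta)$ and $\bar\omega_w(1)/(3B\theta)$, and combine the results with weights $z\gamma(1-u)$ and $z\gamma u$. This shows that $E$ times the second summand is $\succeq-3B\eta\theta(1-E)$.

It remains to treat the columns with $\gamma=0$. Applying \eqref{eqn:transfer} to the indicator of goodness gives $E(1-\gamma)\preceq\eta(1-E)$, and \eqref{eqn:bounded} gives $|N'-N|\preceq12B\theta$. In total,
\begin{equation}\label{eqn:term2}
zE(N'-N)\succeq-15B\eta\theta(1-E).
\end{equation}

\emph{Third term.} The row class specifies the relative position of a subwindow of length $\lambda$ in every window $[w',w'+\lambda')$. Call $w'$ \emph{safe} if
\[
f(\tau)-T'_{w'}(\tau)+\hat\chi\big((\tau-w')/\lambda'\big)\geq\theta/2
\]
for all integers $\tau$ that lie in the window but outside this subwindow. The left-hand side is convex in $\tau$, so a small circuit decides safety by two binary searches. For $w'=w'_V$ the left-hand side is at least $g(\tau)-\theta/4$. Thus $w'_V$ is safe by (a); if $i_k=I$, the condition is vacuous. Let $\gamma'$ indicate that $w'_U$ is safe.

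When $z=0$ and $\gamma'=1$, we have $\psi'+\hat\chi(u')\geq\min\{\theta/2,\,6B\theta+\hat\chi(u')\}=\theta/2$. The left-hand side depends only on the column. Moreover, $\chi'(u')-\hat\chi(u')\succeq0$, since $\chi'-\hat\chi$ is affine and nonnegative at $0$ and $1$. Hence $(1-z)\gamma'(N'-\theta/2)\succeq0$.

For the columns with $\gamma'=0$, use $E'(1-\gamma')\preceq\eta(1-E')$, which follows from \eqref{eqn:transfer}, together with $N'-\theta/2\succeq-9B\theta$. Since $(1-z)E'=E'-zE\succeq E'-E$, we obtain
\begin{equation}\label{eqn:term3}
(1-z)E'N'\succeq\frac\theta2(E'-E)-9B\eta\theta(1-E').
\end{equation}

\paragraph{Summing the levels.}
Put $R_k=\theta_k(1-E_k)$, so that $R_k\succeq0$ and $R_K=0$. Substitute \eqref{eqn:term1}--\eqref{eqn:term3} into \eqref{eqn:split} and reassemble the row classes. This gives
\[
E_{k+1}N_{k+1}-E_kN_k\succeq\Big(\frac12-19B\eta\Big)R_k-\Big(\frac14+5B\eta\Big)R_{k+1}.
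\]
Summing over $0\leq k<K$ and using \eqref{eqn:ends} and $\eta=1/(96B)$, we conclude that
\[
M\succeq E_0N_0+\Big(\frac14-24B\eta\Big)\sum_{k=0}^{K-1}R_k\succeq0.
\]
The slack matrix of $P$ therefore has nonnegative rank polynomial in $L+\cc(P)$, which proves the first inequality.\qed

\end{document}
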